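\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Z}{\mathcal Z}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\dr}{\mathrm{dr}}
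\newcommand{\df}{\mathrm{def}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\sle}{\trianglelefteq}

\title{Decomposition rank of non-simple $\Z$-stable $\Cs$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The decomposition rank of a separable, nuclear and $\Z$-stable $\Cs$-algebra is shown to be zero, one or infinite. It is finite exactly when all traces, bounded or not, on all quotients are quasidiagonal. If the quotients satisfy the UCT, this happens exactly when no simple subquotient is purely infinite and traces vanish on index maps. Along the way we prove that a stably finite nuclear $\Cs$-algebra is quasidiagonal if its quotients satisfy the UCT.
\end{abstract}

\maketitle

\renewcommand*{\thetheorem}{\Alph{theorem}}

\noindent
Tensoring a nuclear $\Cs$-algebra with the Jiang--Su algebra $\Z$ collapses its covering dimension. For nuclear dimension this phenomenon is by now fully understood. For decomposition rank, the older and more demanding notion, much less is known once ideals are present: one knows neither which $\Z$-stable algebras have finite decomposition rank, nor which finite values occur. We organise the paper around the following formulation of the problem.

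\begin{question}\label{QA}
Let $A$ be a separable, nuclear and $\Z$-stable $\Cs$-algebra. Are the following statements equivalent?
\begin{enumerate}[(i)]
\item $\dr(A)<\infty$;
\item $\dr(A)\leq 1$;
\item $A$ has no purely infinite simple subquotient, and for every ideal $I\lhd A$ and every densely finite trace $\tau$ on $I$, the composition
\[
K_1(A/I)\stackrel{\partial}{\longrightarrow}K_0(I)\stackrel{\tau_*}{\longrightarrow}\mathbb R
\]
is zero.
\end{enumerate}
\end{question}

We describe these notions briefly; details are in Section \ref{Prelim}. Decomposition rank \cite{KW} and nuclear dimension \cite{WZ:Adv} both count the order zero maps needed to return from finite dimensional approximations of $A$. Decomposition rank asks in addition that the sum of these maps be contractive. This forces quasidiagonality, so every bound on $\dr(A)$ needs a finiteness hypothesis. Condition (iii) is our candidate for it.

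Traces in this paper are lower semicontinuous and take values in $[0,\infty]$. We call a trace quasidiagonal if it is a limit of traces on finite dimensional algebras along approximately multiplicative maps (Definition \ref{DefQD}). For tracial states this is Brown's notion \cite{B:Mem}. For the trace which is infinite on all non-zero positive elements it is quasidiagonality of the algebra.

\bigskip

For simple, separable, unital, nuclear and $\Z$-stable $A$ with a unique trace, Matui and Sato proved $\dr(A)\leq3$ assuming quasidiagonality \cite{MS:Duke}, and Sato, White and Winter proved $\dimnuc(A)\leq 3$ without this assumption \cite{SWW}. In \cite{BBSTWW,CETWW,CE} the restrictions on traces and units were removed and both bounds were lowered to one; for decomposition rank one needs $A$ stably finite with quasidiagonal traces. The Toms--Winter conjecture has since been proved in full; see \cite{EHSSTW,Th}. Without simplicity, Bosa, Gabe, Sims and White determined both dimensions for $\mathcal O_\infty$-stable algebras \cite{BGSW}, and a recent preprint of OpenAI \cite{OAI} shows that $\dimnuc(A)\leq1$ for every separable, nuclear and $\Z$-stable $A$. For the decomposition rank of non-simple algebras with traces, the best results we know of concern special classes. Tikuisis and Winter obtained $\dr(C_0(X)\otimes\Z)\leq 2$ \cite{TW:APDE}, and Elliott, Niu, Santiago and Tikuisis extended this bound to locally subhomogeneous $\Z$-stable algebras \cite{ENST}.

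Our main theorem gives the optimal bound in general, under a hypothesis which is also necessary.

\begin{theorem}\label{Main}
For a separable, nuclear and $\Z$-stable $\Cs$-algebra $A$ the following are equivalent:
\begin{enumerate}[(a)]
\item $\dr(A)<\infty$;
\item $\dr(A)\leq 1$;
\item every trace on every quotient of $A$ is quasidiagonal;
\item every faithful trace on every primitive quotient of $A$ is quasidiagonal.
\end{enumerate}
\end{theorem}

As decomposition rank zero characterises AF algebras \cite{KW}, this computes $\dr(A)$. The proof does not use \cite{OAI}, and with the hypothesis (d) dropped it gives a new proof of the estimate $\dimnuc(A)\leq 1$ from that paper (Theorem \ref{Estimate}). In the presence of the universal coefficient theorem (UCT) we can decide when (d) holds.

\begin{theorem}\label{MainUCT}
In Question \ref{QA} one always has {\rm(i)}$\Leftrightarrow${\rm(ii)}$\Rightarrow${\rm(iii)}. If every quotient of $A$ satisfies the UCT, then all three statements are equivalent.
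\end{theorem}

We have not been able to prove (iii)$\Rightarrow$(i) without the UCT. For simple, unital and stably finite $A$, condition (iii) is automatic, and the implication asserts that all tracial states on $A$ are quasidiagonal. This is an open problem, known under the UCT by \cite{TWW}. Unbounded traces cannot be left out of Theorem \ref{Main}: Example \ref{Ex} has infinite decomposition rank, although all of its quotients, and all tracial states on their hereditary subalgebras, are quasidiagonal.

\begin{corollary}\label{Cor}
A separable, nuclear and $\Z$-stable $\Cs$-algebra $A$ has $\dr(A)\leq1$ in each of the following cases:
\begin{enumerate}[(1)]
\item every primitive quotient of $A$ has finite decomposition rank, for instance $A=C_0(X)\otimes\Z$, or $A=B\otimes \Z$ with $B$ liminal;
\item $A$ is locally subhomogeneous;
\item $A$ has stable rank one and its quotients satisfy the UCT.
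\end{enumerate}
\end{corollary}

To prove Theorem \ref{MainUCT} we have to deduce quasidiagonality from $K$-theory for algebras with arbitrary ideal lattices. The argument also applies to the question of Blackadar and Kirchberg \cite{BK} whether stably finite nuclear $\Cs$-algebras are quasidiagonal. Positive answers were known for certain extensions \cite{Sp,BD}, for UCT algebras with a faithful tracial state \cite{TWW}, and for traceless algebras \cite{G}.

\begin{theorem}\label{BKThm}
Let $A$ be a separable, nuclear and stably finite $\Cs$-algebra, all of whose stably finite quotients satisfy the UCT. Then $A$ is quasidiagonal. In particular this applies to all separable, stably finite $\Cs$-algebras of type {\rm I}.
\end{theorem}

\bigskip

We now outline the proof of Theorem \ref{Main}. As in \cite{SWW,BBSTWW,OAI}, the two colours come from writing the unit of $\Z$ as a sum of two positive contractions of full spectrum. The basic object is a \emph{block}: a factorisation through a finite dimensional algebra, with one order zero return map, of $a\mapsto ae$ for some approximately central positive contraction $e$. We want $e$ to be close to $1$.

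We first work in a single factor representation, where there is only one trace to consider. Here Connes' theorem and a form of Matui and Sato's property (SI) \cite{MS:Acta} give blocks with $e$ close to $1$ in the strong topology. Quasidiagonality of the trace is what allows the first map of the block to be unital, and this will give contractivity at the end. A convexity argument in the style of \cite{HKW,BCW} then produces a block in $A^\dagger\otimes\Q$, where $A^\dagger$ is the unitisation and $\Q$ is the universal UHF algebra, such that $(\id\otimes\tau_\Q)(1-e)$ is small in norm.

It remains to conjugate $e\otimes h$ close to $1\otimes h$ by an approximately central unitary, for a suitable $h$. This is a non-simple version of \cite[Lemma 5.1]{SWW}. Earlier arguments for such statements use comparison theory in ultrapowers or their relative commutants. We use instead the strong convergence theorem of Haagerup and Thorbj\o rnsen \cite{HT}. It provides a unitary in $\Q$ whose powers move $1-e$ to many almost orthogonal positions, and this reduces the problem to a path of scalar matrices. Neither the ideals nor the traces of $A$ appear in this step.

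Section \ref{Prelim} fixes notation and shows that finite decomposition rank forces traces to be quasidiagonal. Section \ref{Factors} constructs blocks in factor representations, and Section \ref{Large} assembles them and supplies the conjugation. Section \ref{Index} treats index maps and proves Theorem \ref{BKThm}. The remaining results are proved in Section \ref{Last}.

\renewcommand*{\thetheorem}{\roman{theorem}}
\numberwithin{theorem}{section}

\section{Order zero maps and quasidiagonal traces}\label{Prelim}

\noindent
This section collects the standard tools and introduces quasidiagonality for unbounded traces.

\begin{notation}
We fix a free ultrafilter $\omega$ on $\mathbb N$ and write $\prod_\omega D_n$ and $D_\omega$ for norm ultraproducts and ultrapowers. Ideals are closed and two-sided. We write $A^\dagger$ for $A$ with a new unit adjoined, and call $A$ stably finite if $A^\dagger$ is. A completely positive contractive (c.p.c.) map from $A$ to a unital algebra extends to a unital completely positive (u.c.p.) map on $A^\dagger$. The hyperfinite II$_1$ factor is denoted by $\R$. The Choi--Effros lifting theorem is used without comment. The symbol $\approx$ indicates a norm error which can be made as small as we wish through the choices being made.
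\end{notation}

A c.p.c.\ map $\theta:F\to D$ has \emph{order zero} if it preserves orthogonality. For unital $F$ one then has $\theta=\theta(1)\pi(\cdot)$ for a supporting $^*$-homomorphism $\pi:F\to D^{**}$ commuting with $\theta(1)$, and such maps correspond to $^*$-homomorphisms on $C_0(0,1]\otimes F$ \cite{WZ:MJM}. When $F$ is finite dimensional they lift along surjections \cite{L}, so c.p.c.\ maps on $F$ which are approximately order zero are close to c.p.c.\ order zero maps. We apply this to $u^{1/2}\theta(\cdot)u^{1/2}$ and $(1-u)^{1/2}\theta(\cdot)(1-u)^{1/2}$, with $u$ from a quasicentral approximate unit of an ideal in $D$.

One has $\dimnuc(A)\leq d$ if $\id_A$ is a point-norm limit of compositions
\[
A\stackrel{\sigma}{\longrightarrow}F^{(0)}\oplus\dots\oplus F^{(d)}\stackrel{\phi}{\longrightarrow}A
\]
with each $F^{(i)}$ finite dimensional, $\sigma$ c.p.c., and each $\phi|_{F^{(i)}}$ c.p.c.\ order zero. One has $\dr(A)\leq d$ if $\phi$ can also be taken contractive. In that case $\sigma$ can be taken approximately multiplicative \cite[Proposition 5.1]{KW}. Finite decomposition rank passes to ideals and quotients \cite[Section 3]{KW}.

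\begin{lemma}\label{Compress}
Let $C$ be unital and let $\Phi_j:C\to B(H_j)$ be u.c.p.\ maps whose direct sum is completely isometric. Then every u.c.p.\ map $C\to M_k$ is a pointwise limit of compressions of finite direct sums of the $\Phi_j$, with repetitions allowed.
\end{lemma}
\begin{proof}
By Arveson's theorem the map extends to $\prod_jB(H_j)$. The extension is a pointwise limit of normal u.c.p.\ maps \cite[Section 1.6]{BO}, and these are compressions of multiples of the identity representation. Approximate the compressing isometry by one with finite support.
\end{proof}

The lemma applies, for example, to any tail of an asymptotically multiplicative and asymptotically isometric sequence.

\bigskip

A \emph{trace} on $A$ is a lower semicontinuous, additive and homogeneous map $\tau:A_+\to[0,\infty]$ with $\tau(x^*x)=\tau(xx^*)$; see \cite{ERS}. Let $I_\tau$ be the ideal generated by the positive elements of finite trace. Then $\tau((a-\eps)_+)<\infty$ for $a\in (I_\tau)_+$ and $\eps>0$. We call $\tau$ \emph{densely finite} if $I_\tau=A$. Traces $t_n$ on algebras $D_n$ induce a trace on $\prod_\omega D_n$ by
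\begin{equation}
t_\omega(x)=\sup_{\eps>0}\lim_{n\to\omega}t_n((x_n-\eps)_+),
\end{equation}
where $(x_n)$ is a positive lift of $x$ (apply \cite[Lemma 3.1]{ERS} to $\lim_\omega t_n$). If $t_n=t$ is a fixed trace on $D$, then $t_\omega$ extends $t$.

\begin{definition}\label{DefQD}
A trace $\tau$ on a separable nuclear $\Cs$-algebra $A$ is \emph{quasidiagonal} if there are finite dimensional $\Cs$-algebras $F_n$, traces $t_n$ on $F_n$ (possibly taking the value $\infty$), and a $^*$-homomorphism $\sigma:A\to\prod_\omega F_n$ with $\tau=t_\omega\circ\sigma$.
\end{definition}

If $\tau$ is faithful then $\sigma$ is injective, so $A$ is quasidiagonal. Conversely, if $A$ is quasidiagonal, then so is the trace which is infinite on all non-zero positive elements: take $t_n$ of the same kind. For tracial states we recover the definition of \cite{B:Mem}.

\begin{lemma}\label{States}
If $\tau$ is a quasidiagonal tracial state, then the $t_n$ can be chosen to be tracial states.
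\end{lemma}
\begin{proof}
Let $h\in A$ be a strictly positive contraction and lift $\sigma(h)$ to positive contractions $h_n$. Since $\|\tau\|=1$, we have $\lim_\omega t_n(\chi_{(\delta,1]}(h_n))\leq1$ for each $\delta>0$. So there are $\delta_n>0$ with $\lim_\omega\delta_n=0$ such that $P_n=\chi_{(\delta_n,1]}(h_n)$ satisfies $\lim_\omega t_n(P_n)\leq1$. The projection $(P_n)$ acts as a unit on $\sigma(A)$, so this limit is $1$. Pass to $P_nF_nP_n$ and normalise.
\end{proof}

For tracial states the next result is in \cite[Section 8]{BBSTWW}. For an unbounded trace an error of small norm may have large trace, and we need an order estimate.

\begin{proposition}\label{Necessary}
Every trace $\tau$ on a separable $\Cs$-algebra $A$ of finite decomposition rank is quasidiagonal.
\end{proposition}
\begin{proof}
Take a sequence $(F_n,\sigma_n,\phi_n)$ of approximations witnessing $\dr(A)\leq d$, such that $(\sigma_n)$ induces a $^*$-homomorphism $\sigma$. On $F_n^{(i)}$ write $\phi_n=e_{n,i}\pi_{n,i}(\cdot)$, where $e_{n,i}=\phi_n(1_{F_n^{(i)}})$, and extend the supporting $^*$-homomorphism $\pi_{n,i}$ by zero to $F_n$. The c.p.c.\ map $\prod_\omega F_n\to A_\omega$ induced by $(\phi_n)$ has $\sigma(A)$ in its multiplicative domain. Hence $\lim_\omega\|(a-\pi_{n,i}\sigma_n(a))e_{n,i}\|=0$ for $a\in A$. By separability there are $\delta_n>0$ with $\lim_\omega\delta_n=0$ and
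\begin{equation}\label{Nec.1}
\lim_{n\to\omega}\|(a-\pi_{n,i}\sigma_n(a))\chi_{(\delta_n,1]}(e_{n,i})\|=0,\quad a\in A.
\end{equation}
Define $\phi_n':F_n\to A$ by $\phi_n'=\sum_i(e_{n,i}-\delta_n)_+\pi_{n,i}(\cdot)$. This is a sum of order zero maps, so $t_n=\tau\circ\phi_n'$ is a trace.

Fix $a\in A_+$ and $\eps>0$, and let $y_n=(\sigma_n(a)-\eps)_+$. Then $\phi_n'(y_n)\to(a-\eps)_+$ in norm along $\omega$, so $\lim_\omega t_n(y_n)\geq\tau((a-\eps)_+)$. Let $r_n$ be the support projection of $y_n$, and put $x_{n,i}=(e_{n,i}-\delta_n)_+^{1/2}\pi_{n,i}(r_n)\in A_+$. By (\ref{Nec.1}), for $\omega$-almost all $n$,
\[
\phi_n'(y_n)=\sum_ix_{n,i}(\pi_{n,i}\sigma_n(a)-\eps)x_{n,i}\leq\sum_ix_{n,i}ax_{n,i}.
\]
As $\sum_ix_{n,i}^2\leq\phi_n(1)\leq1$, this gives $t_n(y_n)\leq\tau(a)$. Letting $\eps\to0$ we obtain $t_\omega(\sigma(a))=\tau(a)$.
\end{proof}

\section{Blocks in factor representations}\label{Factors}

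\noindent
In this section and the next, $A$ is a separable nuclear $\Cs$-algebra. Our aim here is to construct the following objects in each factor representation of $A$.

\begin{definition}
Let $\F\subset A$ be a finite set of self-adjoint elements, let $\eps>0$, and let $D$ be a $\Cs$-algebra with a unital $^*$-homomorphism $A^\dagger\to D$, which we suppress. An \emph{$(\F,\eps)$-block in $D$} consists of a finite dimensional $\Cs$-algebra $F$, a c.p.c.\ map $\psi:A^\dagger\to F$ and a c.p.c.\ order zero map $\theta:F\to D$, such that the \emph{weight} $e=\theta\psi(1)$ satisfies
\begin{equation}
\|ae-\theta\psi(a)\|<\eps,\quad a\in\F.
\end{equation}
The block is \emph{unital} if $\psi$ is.
\end{definition}

\begin{notation}\label{FactorNot}
Let $B\neq0$ be a separable nuclear $\Cs$-algebra acting non-degenerately on a separable Hilbert space, with $B''$ a factor. Put $M=B''\vt\R$, a factor of type II or III, and identify $B$ with $B\otimes1$. In the type II case let $\Tr$ be a faithful normal semifinite trace on $M$, normalised if $M$ is finite. In the type III case let $\Tr$ be infinite on all non-zero positive elements. Set $I=B\cap I_{\Tr}$. If $I\neq0$, then $I$ acts non-degenerately, as $B''$ is a factor.

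Let $J\lhd M_\omega$ be the kernel of $\Tr_\omega$. It consists of the sequences tending to zero in measure along $\omega$, and these also tend to zero in the strong$^*$ topology. The sequences whose range projections have trace tending to zero are dense in $J$.
\end{notation}

The first lemma combines Glimm's lemma with property (SI). Its proof is the excision argument of \cite{MS:Acta}.

\begin{lemma}\label{Absorb}
Let $\rho:B\to M_\omega$ be completely positive with $\rho(I)\subseteq J$, and let $r\in1\otimes\R$ be a non-zero projection. Then $\rho$ is a point-norm limit of maps $a\mapsto w^*aw$ with $w\in rM_\omega$.
\end{lemma}
\begin{proof}
The maps for which the conclusion holds for every $r$ are closed under point-norm limits. They are also closed under sums, since $r$ splits into two non-zero orthogonal projections commuting with $B$. Let $\mu:B/I\to B$ be a c.p.c.\ splitting. For $u$ in a quasicentral approximate unit of $I$,
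\[
\rho(a)\approx\rho(u^{1/2}au^{1/2})+\rho\big((1-u)^{1/2}\mu(a+I)(1-u)^{1/2}\big).
\]
So it suffices to treat two cases: (1) $\rho(B)\subseteq J$, and (2) $\rho(I)=0$.

By nuclearity of $B$, respectively $B/I$, we may assume that $\rho=\beta\alpha$ for completely positive maps $\alpha:B\to M_k$ and $\beta:M_k\to M_\omega$, where $\beta(M_k)\subseteq J$ in case (1) and $\alpha(I)=0$ in case (2). Factorising the positive matrix $[\beta(e_{ij})]$ writes $\beta$ as a sum of maps $e_{ij}\mapsto y_i^*y_j$. The map $\alpha$ corresponds to a positive functional on $M_k(B)$, respectively $M_k(B/I)$. By the Krein--Milman and Kadison transitivity theorems, it is a limit of sums of maps $a\mapsto[\lambda(d_i^*ad_j)]$, with $\lambda$ a pure state of $B$ and $d_i\in B$. Thus we may assume
\[
\rho(a)=\sum_{i,j=1}^k\lambda(d_i^*ad_j)y_i^*y_j,
\]
with $y_i\in J$ in case (1) and $\lambda(I)=0$ in case (2).

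By \cite[Proposition 2.2]{AAP} there is a positive contraction $f\in B$ with $\lambda(f)=1$ and $fbf\approx\lambda(b)f^2$ on any given finite set. The projection $q=\chi_{[1/2,1]}(f)\in B''$ is non-zero and satisfies $qbq\approx\lambda(b)q$. We claim that there is a partial isometry $s\in M_\omega$ with $ss^*\leq qr$ and $s^*sy_i=y_i$ for all $i$. In case (1) we may assume at the outset that the range projections of representatives of the $y_i$ have trace tending to zero, and the claim follows by comparison with $qr\neq0$. In case (2), $\lambda((f-1/2)_+)\neq0$, so $(f-1/2)_+\notin I$. Hence $q$ and $qr$ are infinite projections, and $s$ can be an isometry in $M$. Now $w=\sum_jd_jsy_j$ lies in $rM_\omega$, and $w^*aw\approx\rho(a)$.
\end{proof}

\begin{lemma}\label{Approx}
Suppose that either
\begin{enumerate}[(i)]
\item $B$ is unital, or
\item the trace $\Tr|_B$ is quasidiagonal.
\end{enumerate}
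Then there are finite dimensional subalgebras $F_n\subset M$ and c.p.c.\ maps $\sigma_n:B\to F_n$, inducing $\sigma:B\to M_\omega$, such that $\sigma_n(a)\to a$ strong$^*$ along $\omega$ for $a\in B$, and $\sigma(b)-b\in J$ for $b\in I$. Under {\rm(i)} we can arrange that $\sigma_n(1)=1_{F_n}$, and under {\rm(ii)} that $\sigma$ is a $^*$-homomorphism.
\end{lemma}
\begin{proof}
By the Kadison--Schwarz inequality, point-weak convergence of c.p.c.\ maps to a $^*$-homomorphism implies point-strong$^*$ convergence.

Suppose first that $I=0$, so that $M$ is infinite. We argue as in \cite[Section 2]{H:JFA} and \cite{BCW}. The inclusion of $B+\mathbb C1$ in $M$ is a point-norm limit of compositions $\beta\alpha$ of u.c.p.\ maps through matrix algebras $M_k$. Under (ii), $B$ is quasidiagonal, so Lemma \ref{Compress} allows us to take $\alpha$ as nearly multiplicative as we like, absorbing the compression into $\beta$. As $M$ is properly infinite, $\beta=S^*j(\cdot)S$ for a unital embedding $j:M_k\to M$ and an isometry $S\in M$ \cite[Proposition 2.1]{H:JFA}. By the Wold decomposition, $S$ is a strong limit of unitaries $U\in M$. Suitable maps $U^*j\alpha(\cdot)U$ therefore converge point-weakly to the inclusion, as required.

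Now suppose that $I\neq0$. Then $M$ is semifinite and injective, so it is $\R$ or $\R\vt B(\ell^2)$ by Connes' theorem \cite{C}. Under (i), take increasing matrix algebras $F_n$ with finite units and strongly dense union. Let $\sigma_n$ be compression by $1_{F_n}$ followed by the trace preserving expectation onto $F_n$. These maps converge to the identity point-weakly on $M$, and in $2$-norm on elements with finite support projections. Hence they converge in measure on $I_{\Tr}$.

Under (ii), take $F_n$, $t_n$ and $\sigma$ from Definition \ref{DefQD}, and discard the summands on which $t_n$ vanishes. We can embed $F_n$ in $M$ so that $t_n=\Tr|_{F_n}$, using Lemma \ref{States} if $M$ is finite. Then $\Tr_\omega\circ\sigma=\Tr|_B$. Let $h$ be a strictly positive contraction in $I$, and let $I_k$ be the hereditary subalgebra generated by $(h-1/k)_+$. The projections $\chi_{(1/k,1]}(h)$ and $(\chi_{(1/k,1]}(\sigma_n(h)))_n$ act as units on $I_k$ and $\sigma(I_k)$ respectively, and their traces are bounded along $\omega$. After conjugating $\sigma$ by a unitary, both lie under one finite projection $p\in M$. So we have two $^*$-homomorphisms from $I_k$ to the tracial ultrapower $pM_\omega p/pJp$ of $pMp$ which agree on the trace. As $I_k$ is separable and nuclear, they are unitarily equivalent; this is a standard consequence of Connes' theorem (see \cite[Proposition 1.1]{Sch}).

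Lifting the unitary and adding $1-p$, we find a unitary $U\in M_\omega$ with $U\sigma(b)U^*-b\in J$ for $b\in I_k$. Kirchberg's $\eps$-test \cite[Lemma A.1]{K} provides one $U$ which works for all $k$, and hence for all $b\in I$. Replace $\sigma$ and the $F_n$ by their conjugates. For $a\in B$ and $b\in I$ we now have $\sigma(a)b\equiv\sigma(ab)\equiv ab$ modulo $J$. Since $I$ acts non-degenerately, $\sigma_n(a)\to a$ strong$^*$ along $\omega$.
\end{proof}

\begin{proposition}\label{FactorBlocks}
Let $\pi$ be a unital factor representation of $A^\dagger$ on a separable Hilbert space, and let $\varphi$ be a normal state on $\pi(A^\dagger)''$. For all $\F$ and $\eps$ there is an $(\F,\eps)$-block in $\pi(A^\dagger)''\vt\R$ whose weight satisfies $(\varphi\otimes\tau_\R)(e)>1-\eps$. If $A$ satisfies condition {\rm(d)} of Theorem \ref{Main}, the block can be taken unital.
\end{proposition}
\begin{proof}
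If $\pi(A)=0$, take $F=\mathbb C$. Otherwise $\pi|_A$ is non-degenerate. For the first assertion let $B=\pi(A^\dagger)$, which satisfies (i) of Lemma \ref{Approx}. For the second let $B=\pi(A)$. This is separable and prime, hence primitive, so it satisfies (ii). We refer to these as cases (i) and (ii), and take $F_n$ and $\sigma$ from Lemma \ref{Approx}. We suppress $\pi$, and write $\varphi$ also for $\varphi\otimes\tau_\R$.

After a small perturbation of $\F$ there are positive contractions $u,u'\in B$ with $u'u=u$, with $ua=a$ for $a\in\F$, and with $\varphi(u)$ close to $1$. In case (i) take $u=u'=1$. Let $P\in\prod_\omega F_n$ be represented by $P_n=\chi_{[1/2,1]}(\sigma_n(u))$. In both cases
\begin{equation}\label{FB.0}
P\sigma(u'^2)P=P,\qquad P\sigma(a)P=\sigma(a),\quad a\in\F\cup\F^2.
\end{equation}

Let $\mathcal D\subset M_\omega$ be the $\Cs$-algebra of sequences converging strong$^*$ along $\omega$, and $\mathcal N\lhd\mathcal D$ the ideal of those with limit zero. Then $\sigma(a)-a\in\mathcal N$ for $a\in B$. Take $z$ from a quasicentral approximate unit of $\mathcal N$, and put $x=(1-z)^{1/2}$ and $\rho=z^{1/2}\sigma(\cdot)z^{1/2}$. Then $\sigma(a)\approx xax+\rho(a)$ on the finite set $\mathcal G=\{u'^2\}\cup\F\cup\F^2$. Since $\lim_\omega\Tr(pz_np)=0$ for every finite projection $p\in M$, we have $z^{1/2}I\subseteq J$, and therefore $\rho(I)\subseteq J$.

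Fix a large $L\in\mathbb N$. Applying Lemma \ref{Absorb} to $L$ orthogonal projections in $1\otimes\R$ gives a row $w\in M_{1,L}(M_\omega)$ with $w^*aw\approx\rho(a)\otimes1_L$ on $\mathcal G$. Put
\[
W_0=(u'\otimes1_{L+1})\begin{bmatrix}x\otimes1_L\\ w\end{bmatrix}(P\otimes1_L)\in M_{L+1,L}(M_\omega).
\]
From now on we omit the identity matrices. By (\ref{FB.0}), $W_0^*W_0\approx P$ and $W_0^*aW_0\approx\sigma(a)$ for $a\in\F\cup\F^2$. So there is $W\approx W_0$ with $W^*W=P$, and expanding gives
\begin{equation}\label{FB.1}
(aW-W\sigma(a))^*(aW-W\sigma(a))\approx\sigma(a^2)-\sigma(a)^2,\quad a\in\F.
\end{equation}

In case (ii) the right side vanishes, and we put $g=P$. In case (i) it lies in the ideal $\mathcal N\cap\prod_\omega F_n$ of $\mathcal D\cap\prod_\omega F_n$. We then put $g=P-z'$, with $z'$ from a quasicentral approximate unit of this ideal; note that $g_n\to1$ strong$^*$. In both cases $g$ is a positive contraction in $P(\prod_\omega F_n)P$ with $g\sigma(a)\approx\sigma(a)g$ and $(\sigma(a^2)-\sigma(a)^2)g\approx0$. Thus (\ref{FB.1}) yields
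\begin{equation}\label{FB.2}
aWgW^*\approx Wg^{1/2}\sigma(a)g^{1/2}W^*,\quad a\in\F.
\end{equation}

Lift $W$ to $(W_n)$ with $W_n^*W_n=P_n$ for $\omega$-almost all $n$, and $g$ to positive contractions $g_n\in P_nF_nP_n$, with $g_n=P_n$ in case (ii). Let $\sigma_n^\dagger:A^\dagger\to F_n$ be the unital extension of $\sigma_n\pi|_A$, and define
\[
F=P_nF_nP_n,\qquad\psi=g_n^{1/2}\sigma_n^\dagger(\cdot)g_n^{1/2},\qquad\theta=W_n(\cdot)W_n^*.
\]
By (\ref{FB.2}), for $\omega$-almost all $n$ this is an $(\F,\eps)$-block in $M_{L+1}(M)\cong B''\vt\R$. It is unital in case (ii).

The first $L$ diagonal entries of its weight $W_ng_nW_n^*$ are close to $u'x_ng_nx_nu'$, and $x_n\to1$ strong$^*$. In case (i), $\lim_\omega\varphi(u'x_ng_nx_nu')=1$. In case (ii), $g_n\geq2\sigma_n(u)-1$, so this limit is at least $2\varphi(u)-1$. With $L$ large and $\varphi(u)$ close to $1$, the required estimate follows.
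\end{proof}

\section{Tracially large blocks and free unitaries}\label{Large}

\noindent
Write $C=A^\dagger$ and $E=\id_C\otimes\tau_\Q:C\otimes\Q\to C$. We first combine the blocks from the previous section into one block in $C\otimes\Q$, and then prove the three lemmas used to correct its weight.

\begin{lemma}\label{Kaplansky}
Let $D\to N$ be a unital $^*$-homomorphism with strongly dense range in a von Neumann algebra $N$ with separable predual, and let $\varphi$ be a normal state on $N$. Given a unital $^*$-homomorphism $C\to D$ and an $(\F,\eps)$-block $(F,\psi,\theta)$ in $N$ with $\varphi(\theta\psi(1))>\gamma$, there is an $(\F,\eps)$-block $(F,\psi,\theta')$ in $D$ with $\varphi(\theta'\psi(1))>\gamma$.
\end{lemma}
\begin{proof}
Let $\mathcal D$ be the $\Cs$-algebra of bounded sequences in $D$ whose images converge strong$^*$. The limit map $q:\mathcal D\to N$ is surjective by Kaplansky's theorem. Lift $\theta$ to a c.p.c.\ order zero map $\theta_1:F\to\mathcal D$. As $u$ runs through a quasicentral approximate unit of $\ker q$, the lifts $\theta_u=(1-u)^{1/2}\theta_1(\cdot)(1-u)^{1/2}$ are asymptotically order zero, and $\|a\theta_u\psi(1)-\theta_u\psi(a)\|$ tends to $\|a\theta\psi(1)-\theta\psi(a)\|$. Perturb a suitable $\theta_u$ to an order zero map, and take a late coordinate.
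\end{proof}

\begin{proposition}\label{LargeBlocks}
For all $\F$ and $\eps$ there is an $(\F,\eps)$-block in $C\otimes\Q$ whose weight satisfies $\|E(1-e)\|<\eps$. If $A$ satisfies condition {\rm(d)} of Theorem \ref{Main}, the block can be taken unital.
\end{proposition}
\begin{proof}
Let $\mathcal W$ be the set of weights of $(\F,\eps)$-blocks in $C\otimes\Q$, using only unital blocks for the second assertion. We claim that for each state $\varphi$ on $C$ there is $e\in\mathcal W$ with $\varphi(E(e))>1-\eps$. For factor states this follows from Proposition \ref{FactorBlocks} and Lemma \ref{Kaplansky}.

In general let $\mu$ be the central measure of $\varphi$ on the state space of $C$. It is concentrated on the factor states, and $L^\infty(\mu)$ is identified with the centre of $\pi_\varphi(C)''$ in such a way that $\varphi(z\pi_\varphi(c))=\int z(\lambda)\lambda(c)\,d\mu(\lambda)$ \cite[Chapter 3]{Sak}. The open sets $\{\lambda:\lambda(E(e))>1-\eps\}$, for $e\in\mathcal W$, cover the factor states. Countably many of them suffice, say those given by blocks $(F_j,\psi_j,\theta_j)$ with weights $e_j$. Making these sets disjoint gives orthogonal central projections $z_j$ with sum $1$. Then
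\[
\Big(\bigoplus_{j\leq m}F_j,\ \bigoplus_{j\leq m}\psi_j,\ \sum_{j\leq m}z_j\theta_j\Big)
\]
is an $(\F,\eps)$-block in $\pi_\varphi(C)''\vt\R$. Its weight $\sum_{j\leq m}z_je_j$ has value greater than $1-\eps$ under $\varphi\otimes\tau_\R$ when $m$ is large. Lemma \ref{Kaplansky} proves the claim.

Consequently the convex hull of $\{E(1-e):e\in\mathcal W\}$ meets the open convex set of self-adjoint elements of $C$ with spectrum in $(-\infty,\eps)$. Indeed, a separating functional would be a positive multiple of a state violating the claim. So there are blocks $(F_j,\psi_j,\theta_j)$ with weights $e_j\in\mathcal W$, and rationals $c_j>0$ summing to $1$, with $\|\sum_jc_jE(1-e_j)\|<\eps$. Choose orthogonal projections $p_j\in\Q$ of trace $c_j$. Then $(\bigoplus_jF_j,\bigoplus_j\psi_j,\sum_j\theta_j\otimes p_j)$ is the required block in $C\otimes\Q\otimes\Q\cong C\otimes\Q$.
\end{proof}

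The next lemma turns smallness under $E$ into approximate orthogonality. The unitary is taken from $\Q$, so it commutes with $C$.

\begin{lemma}\label{Free}
Let $f\in C\otimes\Q$ be a positive contraction with $\|E(f)\|<\eps$, and let $m\in\mathbb N$. There is a unitary $v\in\Q$ with $\|f(1\otimes v^j)f\|<2\eps^{1/2}$ for $1\leq j\leq m$.
\end{lemma}
\begin{proof}
We may assume that $f\in C\otimes M_k$, where $\Q=M_k\otimes\Q$. Let $G$ be the reduced free product of $(M_k,\mathrm{tr})$ and $C(\mathbb T)$ with Haar measure, and let $v$ be the canonical generator of $C(\mathbb T)$. In the free product Hilbert space let $\Pi$ be the projection onto the span of the reduced words beginning with a letter from $M_k$. Then $(1-\Pi)y(1-\Pi)=\mathrm{tr}(y)(1-\Pi)$ for $y\in M_k$, and $\Pi v^j\Pi=0$ for $j\neq0$. The first identity gives $\|f(1-\Pi)\|^2=\|E(f^2)\|<\eps$. The second gives
\[
fv^jf=f(1-\Pi)v^jf+f\Pi v^j(1-\Pi)f.
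\]
Hence $\|fv^jf\|<2\eps^{1/2}$ in $C\otimes G$.

A self-adjoint $k\times k$ matrix with free semicircular and circular entries is semicircular and free from $M_k$ \cite[Section 5.1]{VDN}, and a suitable continuous function of it is a Haar unitary. So $G$ embeds in $M_k\otimes\Cs_r(\mathbb F_{k^2})$, identically on $M_k$. By \cite{HT}, $\Cs_r(\mathbb F_{k^2})$ embeds unitally in an ultraproduct of matrix algebras, and hence in $\Q_\omega$. We obtain a unital $^*$-homomorphism $G\to\Q_\omega$ which is the identity on $M_k$. As $C$ is nuclear, it induces a $^*$-homomorphism $C\otimes G\to(C\otimes\Q)_\omega$. Lift the image of $v$ to a sequence of unitaries and choose a suitable term.
\end{proof}

For $m\geq2$ put $h_m=\mathrm{diag}(1/m,2/m,\dots,1)\in M_m$.

\begin{lemma}\label{Shuffle}
Let $D$ be a unital $\Cs$-algebra containing a positive contraction $f$ and a unitary $v$ with $fv^jf=0$ for $1\leq j<m$. Then there is a unitary $U\in D\otimes M_m$ with $\|U((1-f)\otimes h_m)U^*-1\otimes h_m\|<2/m$.
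\end{lemma}
\begin{proof}
The assignment $e_{ij}\mapsto v^{i-1}fv^{1-j}$ defines a c.p.c.\ order zero map $M_m\to D$. So there is a unital $^*$-homomorphism from $\{g\in C([0,1],M_m):g(0)\in\mathbb C1\}$ to $D$ sending the function $te_{11}$ to $f$. Put $H_t=(1-te_{11})\otimes h_m$. It suffices to find a continuous path of unitaries $U_t\in M_m\otimes M_m$ with $U_0=1$ and $\|U_tH_tU_t^*-H_0\|<2/m$.

The eigenvalues of $H_0$ are $1/m,\dots,1$, each of multiplicity $m$. We have $0\leq H_t\leq H_0$, and the difference has rank at most $m$. By Weyl's inequalities, the eigenvalues of $H_t$ and $H_0$, listed in increasing order, differ by at most $1/m$. The matrix $H_t$ is diagonal with entries affine in $t$. Order the basis so that these entries are increasing for small $t$. Sorting the entries gives a piecewise constant path of permutation matrices $U_t$, equal to $1$ near $0$, such that $U_tH_tU_t^*$ is continuous and within $1/m$ of $H_0$. At each of the finitely many jumps $t_0$, the two permutations differ by a unitary commuting with $H_{t_0}$. The unitary group of this commutant is connected, so we can remove the jump by altering the path on a short interval around $t_0$.
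\end{proof}

\begin{lemma}\label{TwoCopies}
For $r\in\mathbb N$ and $m\geq2$ there are a c.p.c.\ order zero map $\kappa:M_r\otimes M_m\to\Z$ and a unitary $w\in\Z$ such that $k=\kappa(1\otimes h_m)$ satisfies $\|k+wkw^*-1\|<3/m$.
\end{lemma}
\begin{proof}
Let $\nu$ be an atomless probability measure on $[0,1]$ with full support and $\nu([0,1-1/2m])\leq1/2m$. Put $p=rm$. By \cite[Theorem 2.1]{R}, the dimension drop algebra
\[
\{g\in C([0,1],M_p\otimes M_{p+1}):g(0)\in1\otimes M_{p+1},\ g(1)\in M_p\otimes1\}
\]
embeds unitally in $\Z$ so that $\tau_\Z$ restricts to the trace given by $\nu$. Let $\kappa(y)$ be the function $t\mapsto ty\otimes1$. The distribution of $k$ is that of a product of independent variables, one with law $\nu$ and one uniform on $\{1/m,\dots,1\}$. Its distribution function $\Gamma$ is a homeomorphism of $[0,1]$ with $|\Gamma(s)-s|\leq1/m$.

Now $\Gamma(k)$ and $1-\Gamma(k)$ both have Lebesgue distribution and spectrum $[0,1]$. Since $\Z$ has strict comparison, they induce the same map on the Cuntz semigroup of $C_0(0,1]$. Since $\Z$ has stable rank one, they are approximately unitarily equivalent \cite[Theorem 4]{CiE}. Choose $w$ with $\|\Gamma(k)+w\Gamma(k)w^*-1\|<1/m$.
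\end{proof}

\section{Index maps and quasidiagonality}\label{Index}

\noindent
This section provides the quasidiagonality results needed for Theorem \ref{MainUCT}. It is independent of Sections \ref{Factors} and \ref{Large}.

A densely finite trace $\tau$ on $I$ induces $\tau_*:K_0(I)\to\mathbb R$. It is given by $\tau_*([p]-[q])=\tau(p-q)$, for projections $p,q$ over the unitisation of the linear span of $\{a\in I_+:\tau(a)<\infty\}$ with the same scalar part. This is natural for trace preserving $^*$-homomorphisms. If $I\lhd B$, we say that $\tau$ is \emph{index-free} in $B$ when $\tau_*\circ\partial:K_1(B/I)\to\mathbb R$ is zero.

We begin with a single extension. The method is that of Spielberg \cite{Sp} and of Brown and Dadarlat \cite{BD}, combined with Schafhauser's embedding theorem \cite[Theorem A]{Sch}: a separable nuclear UCT algebra with a faithful tracial state has a trace preserving embedding into a simple unital AF algebra with a unique trace.

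\begin{proposition}\label{Relative}
Let $B$ be separable and nuclear, and let $I\lhd B$ be non-zero with $I$ and $B/I$ satisfying the UCT. Let $\tau$ be a faithful, densely finite and index-free trace on $I$. Then there are a simple unital AF algebra $D$ with unique tracial state $\tau_D$, a unital representation $\pi$ of $B^\dagger$ on $H=\ell^2$ with kernel $I$ and infinite multiplicity, and a unital embedding $\Sigma:B^\dagger\to B(H)\otimes D$, such that
\[
\Sigma(b)-\pi(b)\otimes1\in\K\otimes D\quad(b\in B^\dagger),\qquad(\Tr\otimes\tau_D)\circ\Sigma|_I=\tau.
\]
\end{proposition}
\begin{proof}
Let $c\in I$ be strictly positive. The element $h=\sum_n2^{-n}(c-1/n)_+\otimes p_n\otimes e_{nn}$ is full in $I\otimes\Q\otimes\K$ for any non-zero projections $p_n\in\Q$. If these have small enough trace, then $\tau\otimes\tau_\Q\otimes\Tr$ has norm less than $1$ on the hereditary subalgebra $I_0$ generated by $h$. Replace $B$ by $B\otimes\Q\otimes\K$; this preserves the hypotheses, and at the end we restrict to $B\otimes1\otimes e_{11}$. Brown's theorem \cite{Br} gives a trace preserving isomorphism $I\cong\K\otimes I_0$.

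The trace on $I_0$ extends to a faithful tracial state on $I_0^\dagger$, so $I_0$ has a trace preserving embedding into a simple unital monotracial AF algebra. By Elliott's theorem the latter embeds unitally in the AF algebra $D$ whose ordered $K_0$-group is the rational span in $\mathbb R$ of the traces of its projections. Thus $K_0(D)$ is divisible and $(\tau_D)_*$ is injective. Applying Brown's theorem to the hereditary subalgebra of $D$ generated by $I_0$, we get a non-degenerate trace preserving embedding $j:I\to\K\otimes D$.

Extend $j$ to $B\to\mathcal M(\K\otimes D)$. This defines an extension of $B/I$ by $\K\otimes D$ with index map $j_*\partial$. That map is zero, since $(\tau_D)_*j_*\partial=\tau_*\partial=0$. As $K_1(D)=0$ and $K_0(D)$ is divisible, the UCT \cite{RS} shows that the class of the extension in $KK^1(B/I,D)$ vanishes. Let $\pi$ come from a faithful unital representation of $(B/I)^\dagger$ of infinite multiplicity. By Kasparov's theorem \cite[Theorem 6]{Kas}, $\pi\otimes1_D$ defines an absorbing trivial extension of $B/I$. Hence some conjugate $\Sigma$ of $j\oplus(\pi\otimes1)$ by a unitary multiplier agrees with $\pi\otimes1$ modulo $\K\otimes D$. Its unital extension has the required properties.
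\end{proof}

In this situation let $E_n$ be the trace preserving expectations of $D$ onto increasing unital finite dimensional subalgebras $D_n$ with dense union. The u.c.p.\ maps
\begin{equation}\label{Sigman}
\Sigma_n=(\id\otimes E_n)\circ\Sigma:B^\dagger\to B(H)\otimes D_n
\end{equation}
converge to $\Sigma$ in the point-norm topology, and agree with $\pi\otimes1$ modulo $\K\otimes D_n$.

We now pass along a chain of ideals, which need not be well ordered. Jumps in the chain are crossed using Proposition \ref{Relative}. Its continuous parts are crossed by the patching technique from Voiculescu's proof of homotopy invariance \cite{V}; compare \cite{G}. Call a chain of ideals \emph{complete} if it contains $0$ and $A$, and is closed under intersections and closures of unions.

\begin{proposition}\label{Chain}
Let $A$ be separable and nuclear, and let $\mathcal C$ be a complete chain of ideals such that $A/N$ satisfies the UCT for all $N\in\mathcal C$. Suppose that for all consecutive members $N\subsetneq N'$ of $\mathcal C$, the algebra $N'/N$ has a faithful densely finite trace which is index-free in $A/N$. Then $A$ is quasidiagonal.
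\end{proposition}
\begin{proof}
Fix a finite set $\F\subset A$ of self-adjoint contractions and $\eps>0$. Let $C=A^\dagger$ and $H=\ell^2$. For u.c.p.\ $\Phi:C\to B(H)$ put $\Delta_\Phi(a)=\Phi(a^2)-\Phi(a)^2$ and $\df(\Phi)=\max_{a\in\F}\|\Delta_\Phi(a)\|$. For $N\in\mathcal C$, let $\E_\eps(N)$ be the set of such $\Phi$ with $\df(\Phi)<\eps$ which agree modulo $\K$ with a unital representation vanishing on $N$. This set is closed under unitary conjugation and finite direct sums. So a u.c.p.\ map lies in its point-weak closure $\overline\E_\eps(N)$ as soon as its finite dimensional compressions are limits of compressions of members of $\E_\eps(N)$. Write $N\to N'$ if all unital representations on $H$ vanishing on $N$ lie in $\overline\E_{\eps/2}(N')$. Let $\pi_N$ be a unital representation on $H$ with kernel $N$ and infinite multiplicity.

Given u.c.p.\ maps $\Psi,\Phi$ and a positive contraction $G$ of finite rank, put
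\[
\Lambda=G^{1/2}\Psi(\cdot)G^{1/2}+(1-G)^{1/2}\Phi(\cdot)(1-G)^{1/2}.
\]
This map agrees with $\Phi$ modulo $\K$, and tends to $\Psi$ point-weakly as $G\to1$ strongly, uniformly in $\Phi$. If $G$ almost commutes with the images of $\F\cup\F^2$ under $\Psi$ and $\Phi$, then
\begin{equation}\label{Patch}
\Delta_\Lambda(a)\approx G\Delta_\Psi(a)+(1-G)\Delta_\Phi(a)+G(1-G)(\Psi(a)-\Phi(a))^2,\quad a\in\F.
\end{equation}
Up to a small error, the first two terms together have norm at most $\max(\df(\Psi),\df(\Phi))$. Because this is a maximum and not a sum, errors will not accumulate along the chain.

\emph{Step 1. If $N\to N'$, then $\overline\E_\eps(N)\subseteq\overline\E_\eps(N')$.} Let $\Psi\in\E_\eps(N)$ agree modulo $\K$ with a representation $\pi$ vanishing on $N$. Take $G$ from a finite rank approximate unit of $\K$ which is quasicentral for $\pi(C)$, so that $(\Psi(a)-\pi(a))(1-G)\approx0$ on $\F\cup\F^2$. Since $\pi$ is multiplicative, it is a point-strong$^*$ limit of members of $\E_{\eps/2}(N')$. Choose such a member $\Phi$ with $(\Phi(a)-\pi(a))G\approx0$ on $\F\cup\F^2$. Then (\ref{Patch}) applies and its last term is negligible. Thus $\Lambda\in\E_\eps(N')$, and these maps converge to $\Psi$.

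\emph{Step 2. If $N\subsetneq N'$ are consecutive, then $N\to N'$.} The algebra $N'/N$ satisfies the UCT, since $A/N$ and $A/N'$ do. Apply Proposition \ref{Relative} to $N'/N\lhd A/N$. For large $n$ the maps (\ref{Sigman}) give members of $\E_{\eps/2}(N')$, and their direct sum is completely isometric on $C/N$. Now use Lemma \ref{Compress}.

\emph{Step 3. There is $\eta>0$ such that $N\to N'$ whenever $\pi_N$ is within $\eta$ on $\F\cup\F^2$ of a u.c.p.\ map vanishing on $N'$.} Dilate that map to a representation $\Phi$ on $H\oplus H'$ vanishing on $N'$. For $a\in\F$ the off-diagonal corners of $\Phi(a)$ have norm at most $(3\eta)^{1/2}$. Let $\Psi$ be the direct sum of $\pi_N$ and the compression of $\Phi$ to $H'$. Then $\df(\Psi)\leq3\eta$ and $\|\Psi(a)-\Phi(a)\|\leq\eta+(3\eta)^{1/2}$ on $\F$. For small $\eta$, (\ref{Patch}) with quasicentral $G$ shows that $\Psi\in\overline\E_{\eps/2}(N')$. By Lemma \ref{Compress}, compressions of $\pi_N$, and hence of $\Psi$, approximate every u.c.p.\ map from $C/N$ to a matrix algebra. So $N\to N'$.

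\emph{Step 4.} Let $\mathcal C_0=\{N\in\mathcal C:\pi_0\in\overline\E_\eps(N)\}$, which contains $0$, and let $N_*$ be the closure of its union. Let $\mu:C/N_*\to C$ be a u.c.p.\ splitting. For some $N\in\mathcal C_0$ the elements $a-\mu(a+N_*)$, with $a\in\F\cup\F^2$, are within $\eta$ of $N$. Step 3 applied to $\pi_N\circ\mu$ gives $N\to N_*$, so $N_*\in\mathcal C_0$ by Step 1.

Suppose that $N_*\neq A$. By Steps 1 and 2, $N_*$ has no immediate successor in $\mathcal C$, so it is the intersection of the larger members. By nuclearity, $\pi_{N_*}$ is approximated by maps $\beta\alpha$, with $\alpha:C/N_*\to M_k$ and $\beta:M_k\to B(H)$ u.c.p. By Lemma \ref{Compress}, $\alpha$ is approximated by compressions of finite direct sums of representations $\pi_{N'}$ with $N'\supsetneq N_*$. Each such sum vanishes on the smallest $N'$ involved. So Step 3 gives $N_*\to N'$ for some $N'\supsetneq N_*$, and then $N'\in\mathcal C_0$, a contradiction.

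Hence $A\in\mathcal C_0$, and there is $\Phi\in\E_\eps(A)$ with $\|\Phi(a)\|>\|a\|-\eps$ on $\F$. As $\Phi(A)\subseteq\K$, a compression of $\Phi$ to a large finite dimensional subspace satisfies the same two estimates. Since $\F$ and $\eps$ were arbitrary, $A$ is quasidiagonal.
\end{proof}

For Theorem \ref{BKThm} we need to extract index-free traces from stable finiteness. We write $\cl a$ for the Cuntz class of a positive matrix $a$. Recall that a unital algebra is stably finite if and only if $x+n\cl1\leq n\cl1$ implies $x=0$.

\begin{lemma}\label{Minimal}
Let $B$ be separable, nuclear and stably finite. Suppose that $I$ is minimal among the non-zero ideals of $B$ with stably finite quotient. Then $I$ has a faithful, densely finite and index-free trace.
\end{lemma}
\begin{proof}
For Cuntz classes over $B^\dagger$, write $x\sle y$ if $x+n\cl1\leq y+n\cl1$ for some $n$. This preorder is compatible with addition. Let $S$ be the monoid of classes $\cl{(a-\eps)_+}$, with $a\in M_\infty(I)_+$ and $\eps>0$.

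Every non-zero $x\in S$ is an order unit for $(S,\sle)$. To see this, let $L$ be the ideal of all $b\in B^\dagger$ such that each $\cl{(b^*b-\eps)_+}$ is $\sle$ some multiple of $x$. Then $L\neq0$, and $L\subseteq I$ because $B/I$ is stably finite. Suppose that $\cl a+n\cl1\leq n\cl1$ modulo $L$. For $\eps>0$, \cite[Lemma 4.12]{KR} gives $c\in M_\infty(L)_+$ and $\delta>0$ with $\cl{(a-\eps)_+}+n\cl1\leq n\cl1+\cl{(c-\delta)_+}$. Hence $a\in M_\infty(L)$. So $B/L$ is stably finite, and $L=I$ by minimality.

Fix $a\in I_+$ and $0<\eps<\|a\|$, and put $x=\cl{(a-\eps)_+}$, $y=\cl{(a-\eps/2)_+}$ and $z=\cl{(\eps1-a)_+}$. Then $x+z\leq\cl1\leq y+z$. If $(k+1)x\sle kx$ for some $k$, then every multiple of $x$, and so every element of $S$, is $\sle kx$. This gives
\[
y+k\cl1\leq(k+1)y+kz\sle kx+kz\leq k\cl1,
\]
contradicting stable finiteness. Therefore $kx\mapsto k$ is a state on the multiples of $x$. By \cite[Corollary 2.7]{BR} it extends to an additive, $\sle$-monotone map $d:S\to[0,\infty)$. This is strictly positive on non-zero elements, as they are order units. Its regularisation $\cl b\mapsto\sup_{\delta>0} d(\cl{(b-\delta)_+})$ is the dimension function $d_\tau$ of a quasitrace $\tau$ on $I$, which is a trace by exactness \cite[Section 4]{ERS}. It is faithful and densely finite.

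Lift a unitary $u\in M_n((B/I)^\dagger)$ to a contraction $v\in M_n(B^\dagger)$. By functional calculus we can arrange that $b=1-v^*v$ and $c=1-vv^*$ have classes in $S$. The usual formula for the index map gives $\tau_*\partial[u]=\pm(\tau(b)-\tau(c))$. For $0<s<t<1$, the elements $(t-b)_+$ and $(t-c)_+$ are Cuntz equivalent, and
\[
\cl{(b-t)_+}+\cl{(t-b)_+}\leq n\cl1\leq\cl{(t-c)_+}+\cl{(c-s)_+}.
\]
Hence $\cl{(b-t)_+}\sle\cl{(c-s)_+}$. As this holds for all $s<t$, we get $d_\tau((b-t)_+)\leq d_\tau((c-s)_+)$ for all $s<t$. Integrating over $t$ gives $\tau(b)\leq\tau(c)$, and symmetry gives equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BKThm}]
The family of ideals of $A$ with stably finite quotient contains $0$ and $A$. It is closed under intersections. It is also closed under closures of increasing unions, since stable finiteness passes to inductive limits. So a maximal chain in this family is complete. Lemma \ref{Minimal} applies to $N'/N\lhd A/N$ for consecutive members $N\subsetneq N'$, and Proposition \ref{Chain} shows that $A$ is quasidiagonal. Quotients of separable type I algebras satisfy the UCT \cite{RS}.
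\end{proof}

\section{$\Z$-stability and decomposition rank}\label{Last}

\noindent
We now prove the dimension estimate and deduce the remaining results of the introduction. The first assertion below is the theorem of \cite{OAI}; we include it because the two proofs are the same.

\begin{theorem}\label{Estimate}
Let $A$ be separable, nuclear and $\Z$-stable. Then $\dimnuc(A)\leq1$. If $A$ satisfies condition {\rm(d)} of Theorem \ref{Main}, then $\dr(A)\leq1$.
\end{theorem}
\begin{proof}
Fix a finite set $\F\subset A$ of self-adjoint contractions and $m\geq2$, and let $C=A^\dagger$. Choose increasing finite sets $\F_n\supseteq\F$ with union dense in the self-adjoint part of $A$. Proposition \ref{LargeBlocks} gives $(\F_n,1/n)$-blocks $(F_n,\psi_n,\theta_n)$ in $C\otimes\Q$ with weights $e_n$ satisfying $\|E(1-e_n)\|<1/n$. Under (d) we take them unital. Let $e=(e_n)\in(C\otimes\Q)_\omega$. For self-adjoint $a\in C$, the product $ae$ is represented by $(\theta_n\psi_n(a))$ and so is self-adjoint. Thus $e$ lies in $D=(C\otimes\Q)_\omega\cap C'$.

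Lemma \ref{Free} provides a unitary $v\in(1\otimes\Q)_\omega\subseteq D$ with $(1-e)v^j(1-e)=0$ for $1\leq j\leq m$. By Lemma \ref{Shuffle} there is a unitary $U\in D\otimes M_m$ with $\|U(e\otimes h_m)U^*-1\otimes h_m\|<2/m$. Lift $U$ to unitaries $U_n$. Since $U$ commutes with $C$, for a suitable $n$ the map $\psi=\psi_n$ and the c.p.c.\ order zero map $\Theta=U_n(\theta_n(\cdot)\otimes h_m)U_n^*$ satisfy
\begin{equation}\label{Est.1}
\|\Theta\psi(a)-a\otimes1_\Q\otimes h_m\|<2/m,\quad a\in\F\cup\{1\}.
\end{equation}
After a perturbation preserving (\ref{Est.1}), $\Theta$ takes values in $C\otimes M_r\otimes M_m$ for some unital matrix subalgebra $M_r\subset\Q$.

Take $\kappa$ and $w$ from Lemma \ref{TwoCopies}, and define c.p.c.\ order zero maps $F_n\to C\otimes\Z$ by $\Theta^{(0)}=(\id_C\otimes\kappa)\circ\Theta$ and $\Theta^{(1)}=\Ad(1\otimes w)\circ\Theta^{(0)}$. Then
\begin{equation}\label{Est.2}
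\|\Theta^{(0)}\psi(a)+\Theta^{(1)}\psi(a)-a\otimes1_\Z\|<7/m,\quad a\in\F\cup\{1\}.
\end{equation}
When $\psi$ is unital, the case $a=1$ gives
\begin{equation}\label{Est.3}
\|\Theta^{(0)}(1)+\Theta^{(1)}(1)\|<1+7/m.
\end{equation}
Cut both maps down by an element of a quasicentral approximate unit of $A\otimes\Z$, and perturb them to order zero maps into $A\otimes\Z$. This can be done keeping (\ref{Est.2}) for $a\in\F$, and keeping (\ref{Est.3}) in the unital case.

As $A$ is $\Z$-stable, there is a $^*$-homomorphism $\iota:A\otimes\Z\to A$ with $\|\iota(a\otimes1)-a\|<1/m$ on $\F$ \cite[Theorem 2.2]{TW:TAMS}. The composition of
\[
\psi\oplus\psi:A\to F_n\oplus F_n\quad\text{and}\quad(y_0,y_1)\mapsto(1+7/m)^{-1}\iota\big(\Theta^{(0)}(y_0)+\Theta^{(1)}(y_1)\big)
\]
is within $15/m$ of the identity on $\F$. The second map is c.p.c.\ order zero on each summand, and under (d) it is contractive by (\ref{Est.3}).
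\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Finite decomposition rank passes to quotients, so Proposition \ref{Necessary} gives (a)$\Rightarrow$(c). The implications (c)$\Rightarrow$(d) and (b)$\Rightarrow$(a) are trivial, and (d)$\Rightarrow$(b) is Theorem \ref{Estimate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainUCT}]
Theorem \ref{Main} gives (i)$\Leftrightarrow$(ii). Assume (i). Subquotients of $A$ have finite decomposition rank, so they are quasidiagonal, and no simple one is purely infinite. Let $\tau$ be a densely finite trace on $I\lhd A$, and extend it to a trace on $A$ by the value $\infty$ on $A_+\setminus I$. By Proposition \ref{Necessary} it has the form $t_\omega\circ\sigma$ with $\sigma:A\to F_\omega=\prod_\omega F_n$, and $\sigma(I)\subseteq I_{t_\omega}$. Every matrix over $F_\omega$ has a unitary polar decomposition. So unitaries lift from quotients of $F_\omega$, and the index map of $I_{t_\omega}\lhd F_\omega$ is zero. By naturality $\tau_*\partial=0$. This proves (iii).

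Conversely, assume (iii) and that the quotients of $A$ satisfy the UCT. Both assumptions pass to quotients, the first by naturality of $\partial$. A simple subquotient of $A$ is nuclear, $\Z$-stable \cite[Section 3]{TW:TAMS} and not purely infinite. So it has a non-zero densely finite trace \cite[Corollary 5.1]{R}, which is faithful by simplicity and index-free by (iii). Applying Proposition \ref{Chain} to maximal chains of ideals shows that every quotient of $A$ is quasidiagonal.

We verify (d). Let $\tau$ be a faithful trace on a quotient $B$ of $A$, and let $I=I_\tau$. If $I=0$, then $\tau$ is quasidiagonal because $B$ is. Otherwise apply Proposition \ref{Relative} to $\tau|_I$. As $B/I$ is quasidiagonal and $\pi$ has infinite multiplicity, there are finite rank projections $P_n\nearrow1$ on $H$ which asymptotically commute with $\pi(B)$ \cite[Theorem 7.2.5]{BO}. The projections $P_n\otimes1$ then asymptotically commute with $\Sigma(B)$. With $\Sigma_n$ as in (\ref{Sigman}), the maps
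\[
\sigma_n=(P_n\otimes1)\Sigma_n(\cdot)(P_n\otimes1):B\to P_nB(H)P_n\otimes D_n
\]
induce a $^*$-homomorphism $\sigma$. Let $t_n$ be the restriction of $t=\Tr\otimes\tau_D$. For $b\in I_+$ we have $\sigma_n(b)\to\Sigma(b)$ in norm, so $t_\omega(\sigma(b))=t(\Sigma(b))=\tau(b)$.

For $b\in B_+\setminus I$, put $\gamma=\|\pi(b)\|>0$. Since $\pi$ has infinite multiplicity and $\Sigma(b)-\pi(b)\otimes1\in\K\otimes D$, for every $l$ there is a projection $p\in\K\otimes 1$ of trace $l$ with $p\Sigma(b)p\geq(3\gamma/4)p$. Then $p\sigma_n(b)p\geq(\gamma/2)p$ for large $n$, whence $t_n((\sigma_n(b)-\gamma/4)_+)\geq l\gamma/4$. So $t_\omega(\sigma(b))=\infty=\tau(b)$. Thus $\tau$ is quasidiagonal, and Theorem \ref{Main} gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
In case (1), Proposition \ref{Necessary} gives condition (d). In the two examples the primitive quotients are of the form $\K(H)\otimes\Z$, which has decomposition rank one. In case (2), $\dr(A)\leq2$ by \cite{ENST}, and Theorem \ref{Main} applies. In case (3), stable rank one passes to subquotients, rules out pure infiniteness, and forces all index maps to vanish. So Theorem \ref{MainUCT} applies.
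\end{proof}

Finally we show that the condition on unbounded traces does not follow from the familiar ones. Compare \cite{LZ}, which constructs a strongly quasidiagonal $\Z$-stable extension that is not locally subhomogeneous.

\begin{example}\label{Ex}
Let $I$ be the stable simple AF algebra with $K_0(I)=\mathbb Q^2$ and the strict order. It has densely finite traces $\tau_1,\tau_2$ inducing the two coordinate maps. By the UCT there is an essential extension
\[
0\to I\to B\to C(\mathbb T)\to0
\]
whose index map sends the generator of $K_1(C(\mathbb T))$ to $(1,-1)$. Let $A=B\otimes\Z$. The trace $\tau_1\otimes\tau_\Z$ on $I\otimes\Z$ is not index-free, so $\dr(A)=\infty$ by Theorem \ref{MainUCT}.

On the other hand $\tau_1+\tau_2$ is index-free. So $B$ is quasidiagonal, by Proposition \ref{Chain} for the chain $0\subset I\subset B$, and hence so is $A$. Every proper quotient of $A$ is a quotient of $C(\mathbb T)\otimes\Z$, and is also quasidiagonal. All subquotients of $A$ satisfy the UCT, so every tracial state on a hereditary subalgebra of a quotient of $A$ is quasidiagonal by \cite{TWW}.
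\end{example}

\end{document}
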